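\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\CC{\mathbb{C}}\def\QQ{\mathbb{Q}}\def\ZZ{\mathbb{Z}}\def\RR{\mathbb{R}}
\def\PP{\mathbb{P}}\def\VV{\mathbb{V}}\def\MM{\mathbb{M}}\def\TT{\mathbb{T}}
\def\Gm{\mathbb{G}_m}
\def\cv{\mathcal{V}}\def\co{\mathcal{O}}\def\ci{\mathcal{I}}\def\cp{\mathcal{P}}
\def\cl{\mathcal{L}}\def\cb{\mathcal{B}}
\def\fg{\mathfrak{g}}\def\fk{\mathfrak{k}}\def\fa{\mathfrak{a}}
\def\gr{\mathrm{Gr}}\def\ord{\mathrm{ord}}\def\Hom{\mathrm{Hom}}\def\Sym{\mathrm{Sym}}
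\def\BBH{\overline{\mathcal{M}}^{\mathrm{BBH}}}

\begin{document}

\title[Special geometry and Baily--Borel compactifications]{Special geometry and Baily--Borel compactifications:\\ the Hodge line in weight three and cubic sevenfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hodge line bundle of every complete integral variation of Hodge structure of Calabi--Yau threefold type is semiample. The variation need not come from Calabi--Yau varieties. The theorem applies to Fano manifolds of Calabi--Yau type and to quasi-homogeneous singularities whose spectrum has length three. It also yields Park's conjecture for cubic sevenfolds: the moduli space of $2$-rational cubics has a Baily--Borel compactification, and the period map is regular at every $2$-log-canonical cubic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

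To compare a geometric compactification of moduli with a Hodge-theoretic one, two things are needed: a projective target for the period map, and a class of singular fibers on which that map remains defined. Kerr and Laza \cite{KL} addressed the second point. They showed that $k$-log-canonical (equivalently, $k$-Du Bois) singularities leave the outer $k+1$ Hodge pieces undisturbed, and they introduced the $k$-rational singularities; see also \cite{FL}. For cubic fourfolds, where the target is a classical Baily--Borel compactification, this explains much of the picture found in \cite{La,Lo}.

Outside the Hermitian symmetric case it is the target that is hard to construct. The natural candidate is the ample model of the Hodge line bundle, so one has to prove that this bundle is semiample. For families of Calabi--Yau varieties this was done by Bakker, Filipazzi, Mauri and Tsimerman \cite{BFMT}. Their proof uses the birational geometry of the limits, through results of Ambro and Koll\'ar, and they show that semiampleness fails for general variations of Calabi--Yau type. A Fano variety whose middle cohomology is of Calabi--Yau type has no such birational theory. Park \cite{Pa1} conjectured that for hypersurfaces the compactification exists all the same, with the higher singularities playing the roles of canonical and log-canonical ones. Here we prove semiampleness in weight three using only the \emph{special geometry} of Bryant and Griffiths \cite{BG}, a structure which these moduli spaces share with those of Calabi--Yau threefolds.

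\subsection*{Set-up and Overview of results}
We fix
\begin{equation}\label{setup}
\parbox{0.86\textwidth}{\itshape a smooth projective variety $Y$ of dimension $m$, a simple normal crossing (snc) divisor $D$, and a polarized $\ZZ$-variation of Hodge structure $\VV$ on $Y\setminus D$, of weight $3$, with Hodge numbers $(1,m,m,1)$ and unipotent local monodromy.}
\end{equation}
Write $(H,Q)$ for the rational fiber and its polarization, $(\cv,\nabla,F^\bullet)$ for the canonical extension, $\theta=\gr_F\nabla$ for the Higgs field, and $\lambda=F^3\cv$ for the \emph{Hodge line}. We call $\VV$ \emph{complete} if the top component of $\theta$,
\[
\kappa\colon T_Y(-\log D)\longrightarrow \Hom(\lambda,F^2/F^3),
\]
is an isomorphism at a general point.

\begin{thmx}[cf. \S\ref{S5}]\label{tA}
If $\VV$ is complete, then $\lambda$ is semiample. In particular the ring $\bigoplus_k H^0(Y,\lambda^k)$ of automorphic forms is finitely generated.
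\end{thmx}

\noindent The difficulty lies in $D$, where $\kappa$ acquires a kernel whose leaves could a priori be transcendental. For a stratum $Y_I$ of $D$, let $Y_I^\sharp\to Y_I$ be the product of the punctured normal bundles of the components $D_i$, $i\in I$. This is the space which carries the limiting mixed Hodge structures.

\begin{thmx}[cf. Theorem \ref{main}]\label{tB}
Let $\VV$ be complete. If $\lambda$ is flat along a connected, locally closed complex submanifold of $Y_I^\sharp$, then it is flat along the Zariski closure of that submanifold.
\end{thmx}

\noindent Our main application is to cubic sevenfolds, whose middle cohomology has Hodge numbers $(1,84,84,1)$. They are the first Fano case of Park's conjecture after cubic fourfolds.

\begin{thmx}[cf. \S\ref{S6.1}]\label{tC}
Let $\mathcal M$ be the GIT moduli space of cubic sevenfolds with $2$-rational singularities.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=0.9cm]
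\item $\mathcal M$ is a dense open subset of a normal projective variety $\BBH$ on which the Hodge line extends to an ample $\QQ$-line bundle.
\item For a family of smooth cubic sevenfolds over the complement of an snc divisor in a smooth variety $X$, the moduli map extends to $X\to\BBH$, and the ample bundle pulls back to the canonical extension of the Hodge line.
\item The period map $|\co_{\PP^8}(3)|\dashrightarrow\BBH$ is regular at every $2$-log-canonical cubic.
\end{enumerate}
\end{thmx}

\begin{corx}[cf. \S\ref{S6.2}]\label{cD}
The Hodge line is semiample \textup{(}on any projective snc compactification of the base with unipotent local monodromy\textup{)} for
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=0.9cm]
\item every generically versal family of Fano manifolds of Calabi--Yau type, in the sense of Iliev--Manivel \cite{IM}\textup{;} and
\item the family of all isolated quasi-homogeneous singularities with given weights $w_1,\dots,w_{n+1}$ satisfying $\sum(1-2w_i)=3$.
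\end{enumerate}
\end{corx}

\begin{rem}[\emph{Scope}]
We do not prove Park's conjecture in general. It remains open for hypersurfaces of Calabi--Yau type of Hodge level at least four, such as quartic sixfolds. Weight three is essential in \S\ref{S3}.
\end{rem}

\begin{rem}[\emph{Earlier work}]
The passage from Theorem \ref{tB} to Theorem \ref{tA} uses the semiampleness criterion of \cite{BFMT}, reproved in \cite{HLS}. What is new is that completeness implies its hypotheses. The Griffiths line bundle is always semiample \cite{BFMT}, but it gives a different compactification, to which the period map of cubic sevenfolds extends only over nodal cubics \cite{Pa2}. The use of Ax--Schanuel to study the leaves of a period foliation follows work on Betti maps \cite{ACZ,Gao}. The prolongation in \S\ref{S3} is Cartan's, and \S\ref{S4} is modeled on the negativity lemma of birational geometry.
\end{rem}

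\subsection*{Structure of the paper}
In \S\ref{S1} we restate Theorem \ref{tB} as a property of divisors over $Y$. In \S\ref{S2} we attach to a divisor $E$ the order $e(E)$ to which the periods of $\lambda$ stay on their limiting image. The Hodge-theoretic heart of the paper is \S\ref{S3}. Along the directions in which $\kappa$ degenerates fastest, the leading term of the Yukawa cubic lies in the prolongation of the monodromy Lie algebra, and this forces any counterexample $E$ to be covered by curves of a special kind. In \S\ref{S4} we choose an extremal counterexample and show that it contains no such curves. Theorem \ref{tA} is deduced in \S\ref{S5}, and the applications occupy \S\ref{S6}.

\subsection*{Synopsis of results used}
Let $S$ be an irreducible subvariety of a stratum $Y_I$. Its \emph{core} $\TT_S$ (the transcendental part, in the language of \cite{BFMT}) is the unique simple subquotient of the limiting variation over $S$ with $F^3\ne0$. On a log resolution of $\bar S$, the bundle $\lambda$ is the canonical extension of $F^3\TT_S$. It is big if the top Higgs field of $\TT_S$ is generically injective, and if $S$ is a curve it has degree zero only when $F^3\TT_S$ is flat \cite[Lemmas 2.4, 2.5]{HLS}.

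\begin{thm}[{\cite[Thm.~1.6]{BFMT}; see \cite[Def.~2.6]{HLS}}]\label{crit}
The line $\lambda$ is semiample provided that
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=0.9cm]
\item $\lambda|_{\bar S}$ is big whenever the period map of $\TT_S$ is generically immersive\textup{;} and
\item for every map $c\colon C\to Y$ from a projective nodal curve, $c^*\lambda$ is torsion if it is torsion on each normalized component.
\end{enumerate}
\end{thm}

Next, consider an admissible graded-polarizable $\ZZ$-variation of mixed Hodge structure (VMHS) on a smooth irreducible variety $A$. Let $G$ be the identity component of the Zariski closure of its monodromy, and $\fg$ its Lie algebra.
\begin{enumerate}[label=\textbf{(M\arabic*)},leftmargin=1.4cm]
\item $G$ has no nontrivial characters, $\fg$ is a sub-VMHS of the endomorphisms, and the Higgs field takes values in $\gr_F^{-1}\fg$. The invariants of $G$ form a sub-VMHS with flat Hodge filtration. (These are the normality and fixed part theorems \cite{An,SZ}.)
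\item The fibers of the period map are algebraic \cite{BBT2}. So if the Hodge filtration is flat along a Zariski dense connected submanifold, then it is flat on $A$ and $G=1$.
\item (Ax--Schanuel, \cite[Thm.~1.1]{BT}; see also \cite{BCFN}.) After a finite \'etale cover, the Zariski closure of a multivalued flat frame $\Lambda$ is a principal $G_\CC$-bundle $\Omega\to A$. Let $\mathcal W\subset\Omega$ be an irreducible subvariety, and $\mathcal U$ a component of $\mathcal W\cap\Lambda$ with Zariski dense image in $A$. Then $\dim\mathcal W-\dim\mathcal U\ge\dim G$.
\end{enumerate}
Finally, ideals on regular excellent $\QQ$-schemes have a principalization which commutes with regular morphisms \cite{Te}.

\section{Null directions at the boundary}\label{S1}

Until \S\ref{S6}, $\VV$ is complete. By a \emph{model} we mean a proper modification $X$ of $Y$ (an \emph{algebraic} model, taken projective) or of a small open set in $Y$ (an \emph{analytic} one), where $X$ is smooth and has an snc boundary containing the preimage of $D$. We use the letters $D,\cv,\lambda,\kappa$ on every model.

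Near a stratum $X_I=\{z_i=0\ (i\in I)\}$ there is a \emph{Deligne frame} $\cv=H\otimes\co$, in which $\nabla=d+\sum N_i\,d\ell(z_i)$, where $\ell(z)=\frac{\log z}{2\pi\sqrt{-1}}$. The nilpotent orbits
\[
\exp\Big(\sum\nolimits_{i\in I}\ell(z_i)N_i\Big)\,F^\bullet|_{X_I},
\]
together with the weight filtration of $\sum N_i$, form an admissible graded-polarizable $\ZZ$-VMHS on the torus bundle $X_I^\sharp$ \cite{CKS,Ka}. The tangent bundle of $X_I^\sharp$ is the pullback of $T_X(-\log D)$. Where the $|z_i|$ are small, the nilpotent orbit is also a \emph{pure} Hodge structure polarized by $Q$ \cite{Sch}; we call such points \emph{polarized}. A map of models induces maps of these torus bundles, by taking leading terms, and the variations correspond under pullback.

For $S\subset X_I$ write $S^\sharp$ for its preimage. A \emph{divisor over $Y$} is a boundary component $E$ of an algebraic model, and $E^\sharp$ refers to its open stratum. If $S\subsetneq X$, then $S^\sharp$ is dominated by $E^\sharp$, where $E$ is obtained by blowing up $S$.

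A \emph{boundary family} is a connected complex manifold $Z$ with a holomorphic map to some $X_I^\sharp$. On it, $\lambda$ defines a multivalued map $Z\to\PP(H_\CC)$. The tangent vectors killed by this map are \emph{null}, its generic rank is the \emph{rank} $r(Z)$, and the points where this rank is attained are \emph{regular}. For algebraic $S$, the regular locus of $S^\sharp$ is the preimage of a Zariski open subset of $S$. We write $r(E)$ for $r(E^\sharp)$.

\begin{defn}
$Z$ is \emph{integrable} if, on its universal cover, there is a rational subspace $\MM\subset H$ which is everywhere a sub-MHS containing $\lambda$, and whose Higgs field kills the null vectors at all regular points. A divisor $E$ is integrable if $E^\sharp$ is.
\end{defn}

A subspace $\MM$ is a sub-MHS exactly when its Pl\"ucker vector $p$ is a Hodge class, since $\MM=\ker(p\wedge\cdot)$. So all these conditions are analytic, and it suffices to check them at a very general point. Intersecting $\MM$ with its translates, we may take it to be monodromy invariant.

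\begin{lem}\label{basic}
\textup{(i)} If $Z$ is integrable and the image of $Z'\to Z$ contains a regular point, then $Z'$ is integrable.

\textup{(ii)} An algebraic boundary family is integrable if and only if the null leaf through a very general point is algebraic. In particular, integrability is unchanged under dominant algebraic maps.

\textup{(iii)} Let $E$ be a boundary component of a model and $x\in E\cap X_J$. Suppose that $\kappa|_E$ has constant rank near $x$. If $E^\sharp$ is integrable near $x$, so is $X_J^\sharp$.
\end{lem}

\begin{proof}
For (i), pull back $\MM$. For (ii), if $\MM$ exists then the null leaves are open in the fibers of its period map, because $F^3\MM=\lambda$. They are algebraic by (M2). Conversely, the group $G$ of an algebraic leaf fixes $\lambda$ pointwise by (M1), and $\MM=H^G$ has the required properties at the very general point.

For (iii), take $\MM$ invariant under the local monodromy, so that every $N_i$ kills $p$. Say $p\in W(N_E)_{2a}\cap F^a$ on $E^\sharp$. By continuity $p\in F^a$ along all of $E$. At a point of $E\cap X_{J'}$ the weight filtration is the relative weight filtration of $N=\sum_{J'}N_i$ with respect to $W(N_E)$ \cite{CK}, and therefore \cite[\S2]{SZ}
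\begin{equation}\label{relwt}
W(N_E)_k\cap\ker N\subset W(N)_k .
\end{equation}
So $p$ is a Hodge class, and $\MM$ is a sub-MHS, at every point of $E$ near $x$. By strictness, $p\wedge F^b=F^{a+b}\cap(p\wedge H)$. The dimension of the left side is lower semicontinuous and that of the right side is upper semicontinuous, so the $F^b\MM$ are subbundles on $E$. As $\ker(\kappa|_E)$ is a subbundle too, the vanishing of the Higgs field of $\MM$ on it extends to $X_J$.
\end{proof}

\begin{thm}\label{main}
Every divisor over $Y$ is integrable.
\end{thm}

The proof takes up \S\S\ref{S2}--\ref{S4}. The theorem implies that $S^\sharp$ is integrable for every irreducible algebraic $S\subset Y_I$; for $S$ open in $Y$ there are no null vectors at regular points. Theorem \ref{tB} follows. Indeed, let $S$ be the Zariski closure of the image of the given submanifold in $Y_I$. The Hodge filtration of $\MM$ is flat along the submanifold, hence along its Zariski closure by (M2).

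\section{Contact with the limiting periods}\label{S2}

We now measure how closely the periods of $\lambda$ follow their limit.

\begin{defn}
A \emph{flat germ} at $x\in X_I$ is a germ of submanifold $M\subset\PP(H_\CC)$ at the point $\lambda_x$, read in a Deligne frame, to which the vector fields $N_i$ ($i\in I$) are tangent. Its ideal $\ci_M$ is the pullback of the ideal of $M$ under $\lambda\colon(X,x)\to\PP(H_\CC)$.
\end{defn}

Suppose that we change coordinates, move to a nearby zero of $\ci_M$, or pull back to another model. The frame then changes by a constant matrix and by a factor $\exp(\sum g_iN_i)$, where the $g_i$ are holomorphic and vanish at the base point. This factor preserves $M$. So in each case we obtain a flat germ of the same dimension, whose ideal is the pullback of $\ci_M$.

A boundary family lying over the zero set of $\ci_M$ is mapped by $\lambda$ into $M$. Its rank is therefore at most $\dim M$, and in the case of equality $M$ is its local image. Conversely, if $S^\sharp$ has constant rank, its local image is a flat germ at each point of $S$. We write $\ci_S$ for the resulting analytic ideal near $S$, and $I_S$ for the reduced ideal of $S$.

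For a divisor $E$ with $r(E)<m$, put
\[
e(E):=\ord_E\,\ci_E .
\]
This is positive, and it is finite because $\kappa$ is generically injective. By the previous paragraph,
\begin{equation}\label{compat}
\text{if $\dim M=r(E)$ and $\ci_M$ vanishes along $E$, then }\ \ord_E\,\ci_M=e(E).
\end{equation}
The same definition and formula apply to boundary components of analytic models.

\begin{lem}\label{formal}
Let $S\subset X_I$ be algebraic and irreducible, with $r(S^\sharp)<m$, and let $\Delta$ be an effective divisor on $X$. After shrinking $S$ the following hold.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=0.9cm]
\item The ideals $\ci_S+I_S^n$ are algebraic.
\item There is a finite set $\Pi\subset\ZZ^2$ with the following property. At each $x\in S$ there is an analytic model on which $\ci_S$ and $\Delta$ become divisors supported in the boundary, and all pairs of multiplicities $(\ord\,\Delta,\ord\,\ci_S)$ lie in $\Pi$.
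\end{enumerate}
\end{lem}

\begin{proof}
Take $S$ affine, with \'etale coordinates $(z,w)$ such that $S=\{z=0\}$ and $D$ is defined by some of the $z_j$. The formal neighborhood of $S$ has coordinate ring $R=\co(S)[[z]]$. Since the residues are nilpotent, recursion in the powers of $z$ gives a unique isomorphism $\cv\otimes R\cong(\cv|_S)[[z]]$ which is the identity modulo $z$ and carries $\nabla_{z_j\partial_{z_j}}$ to $z_j\partial_{z_j}+\mathrm{Res}_j$. By uniqueness it is the Taylor expansion of the Deligne frame.

Let $\omega$ generate $\lambda$. Among the commuting vector fields $z_j\partial_{z_j},\partial_{w_k}$, choose $u_1,\dots,u_r$ on whose span $\kappa|_S$ is injective, where $r=r(S^\sharp)$. The flat germ in $\PP(\cv_x)$ has the Taylor parametrization $t\mapsto\sum_a\frac{t^a}{a!}(\nabla_u^a\omega)(x)$, and the coefficients are regular in $x\in S$. By the formal implicit function theorem its equations have coefficients in $\co(S)$. Substituting the expansion of $\omega$ gives an ideal of $R$ which generates $\ci_S\hat\co_{X,x}$ for every $x\in S$. This proves (i).

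The ring $R$ is excellent \cite{Va}. Apply functorial principalization to the product of the ideals $\ci_S$, $I_D$ and $\co(-\Delta)$, both over $R$ and over $\co^{\mathrm{an}}_{X,x}$. The two results agree over $\hat\co_{X,x}$, and only finitely many divisors appear over $R$. This proves (ii).
\end{proof}

We also need the leading term along a divisor $E=\{s=0\}$. Shrink $E$ so that $E^\sharp$ has constant rank and $\ci_E=(s^e)$. Let $\hat M\subset H_\CC$ be the cone over the flat germ. Projecting onto $\hat M$ along a complementary linear subspace, we write a generator of $\lambda$ as
\begin{equation}\label{expand}
\omega=\omega_0+s^e\xi,\qquad \omega_0\in\hat M,\qquad \cp:=T_{\omega_0}\hat M .
\end{equation}
On $E^\sharp$ the bundle $\cp$ is spanned by $\omega$ and its first derivatives. So it is an algebraic subbundle of $F^2$, and it is flat along null leaves. Reading $s$ as the fiber coordinate of $E^\sharp$, the rule $\omega\mapsto s^e\,\xi|_E$ defines a nowhere vanishing section
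\[
\eta\in H^0\big(E^\sharp,\Hom(\lambda,\cv/\cp)\big).
\]
It is the leading term of $\lambda$ in the normal bundle of $M$. It is thus independent of choices, and it is algebraic by the proof of Lemma \ref{formal}.

\section{The Yukawa cubic}\label{S3}

In this section we show that a non-integrable divisor is covered by curves along which both $\lambda$ and $\eta$ are constant. We begin with linear algebra.

For $C\in\Sym^3H_\CC^\vee$ and $a\in H_\CC$, define $C_a\in\mathfrak{sp}(H_\CC)$ by $Q(C_ab,c)=C(a,b,c)$. Thus $C_ab=C_ba$. For a Lie subalgebra $\fg\subset\mathfrak{sp}(H_\CC)$ put
\[
\fg^{(1)}=\{C\mid C_a\in\fg\text{ for all }a\},\qquad
\fk=\mathrm{span}\{C_a\mid C\in\fg^{(1)},\ a\in H_\CC\}.
\]
The prolongation $\fg^{(1)}$ is a $\fg$-module, and $\fk$ is an ideal of $\fg$.

\begin{lem}\label{linalg}
Let $(H,F^\bullet,Q)$ be a polarized Hodge structure of type $(1,m,m,1)$, with $F^3=\CC\omega$. Suppose that $\fg$ is defined over $\RR$ and that $\fg\omega\subset F^2$. Then $\fk$ kills every vector $a$ such that $\fg a\subset F^2$.
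\end{lem}

\begin{proof}
Suppose that $\fg a$ and $\fg b$ lie in $F^2$, and let $C\in\fg^{(1)}$. Then
\[
C_a\bar b=C_{\bar b}\,a\in\fg\bar b\cap\fg a\subset\bar F^2\cap F^2=0 .
\]
Applying this to $g\cdot C$, for $g\in\fg$, gives $C_{ga}\bar b+C_{g\bar b}\,a=0$. The first term lies in $\bar F^2$ and the second in $F^2$, so both vanish.

Now let $x=C_ca$ with $c$ arbitrary, so that $x\in\fg a\subset F^2$. By the symmetry of $C$, we have shown that $x$ is $Q$-orthogonal to $\bar b$ and to $\fg\bar b$. Taking $b=\omega$ gives $x\in H^{2,1}$. Taking $b=a$ gives $Q(x,\bar x)=0$. Hence $x=0$.
\end{proof}

The hypothesis of this lemma will be supplied by Ax--Schanuel.

\begin{lem}\label{AS}
In the setting of \textup{(M3)}, let $\sigma$ be an algebraic section of the flat bundle associated with a linear or projective representation of $G_\CC$. If $\sigma$ is flat along a Zariski dense connected submanifold $\cl\subset A$, then $\nabla_{TA}\,\sigma=\fg\cdot\sigma$ at a general point of $A$.
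\end{lem}

\begin{proof}
Let $\sigma_0$ be the value of $\sigma$ along $\cl$ in the frame $\Lambda$. Let $\mathcal W\subset\Omega$ be the set of frames in which $\sigma$ equals $\sigma_0$. Its image in $A$ is constructible and contains $\cl$. So after shrinking $A$, the variety $\mathcal W$ is a torsor under the stabilizer of $\sigma_0$, and the multivalued map defined by $\sigma$ takes values in the orbit $G\sigma_0$. The fiber of this map over $\sigma_0$ is $\mathcal W\cap\Lambda$. By (M3), its components through $\cl$ have codimension at least $\dim G\sigma_0$. Hence the generic rank of the map is $\dim G\sigma_0$.
\end{proof}

\begin{prop}\label{curves}
Let $E$ be a non-integrable divisor over $Y$. Then a very general polarized point of $E^\sharp$ lies on an algebraic curve along which $\lambda$ and $\eta$ are flat. This curve is not a fiber of $E^\sharp\to E$.
\end{prop}

\begin{proof}
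Since $E$ is not integrable, $r(E)<m$. We shrink $E$ freely, write $\mathcal T=T_X(-\log D)$ and $\mathcal E=F^2/F^3$, and identify $\kappa$ with the map $u\mapsto\theta_u\omega$ from $\mathcal T$ to $\mathcal E$.

\smallskip
$\underline{\text{Step 1}}$: \emph{Thin vectors.}
By completeness there is a least integer $\gamma$ with $s^\gamma\mathcal E\subset\kappa(\mathcal T)$, and $\gamma\ge1$. The sheaf
\[
\mathcal T_\gamma=\kappa^{-1}(s^\gamma\mathcal E)=\{u\in\mathcal T\mid\nabla_u\omega\in\co\omega+s^\gamma\cv\}
\]
is closed under brackets, and its image in $\mathcal T|_E$ is nonzero. This image defines a foliation of $E^\sharp$ by null vectors, which we call \emph{thin}.

Now use \eqref{expand}. As $N_E$ is tangent to $\hat M$, we have $\nabla_u\omega_0\in\cp$ for all $u\in\mathcal T$. The resulting map $\mathcal T\to\cp/\co\omega_0$ is onto. Its kernel $\mathcal K$ is a subbundle, and $\mathcal K|_E$ consists of the null vectors. If $u\in\mathcal K$ and $\nabla_u\omega_0=f\omega_0$, then
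\[
\nabla_u\omega-f\omega=(\nabla_u-f)(s^e\xi)\in F^2\cap s^e\cv .
\]
Consequently
\begin{equation}\label{transv}
\nabla_u\eta\in\Hom(\lambda,F^2/\cp)\quad\text{for all null vectors }u,
\end{equation}
and \emph{if $\gamma\le e$, then every null vector is thin}.

Suppose instead that $\gamma>e$, and let $u\in\mathcal T_\gamma$, say $\nabla_u\omega\equiv f\omega$ modulo $s^{e+1}\cv$. Then $(\nabla_u-f)(s^e\xi)\in\cp+s^{e+1}\cv$. Hence \emph{if $\gamma>e$, then $\eta$ is flat along thin vectors}.

\smallskip
$\underline{\text{Step 2}}$: \emph{The cubic.}
For $a\in\mathcal E$ put $u_a=\kappa^{-1}(s^\gamma a)$, and set
\[
C(a,b,c)=Q(\theta_{u_a}b,c)\qquad(a,b,c\in\mathcal E).
\]
This is symmetric in $(b,c)$ because $\theta$ preserves $Q$. It is symmetric in $(a,b)$ because $s^\gamma\theta_{u_a}b=\theta_{u_a}\theta_{u_b}\omega$ and the Higgs fields commute.

Restrict to $E$. There $\theta_{u_a}$ vanishes on $\gr_F^3$, and by duality on $\gr_F^1$. Extending $C$ by zero, we obtain a symmetric cubic form on $\gr_FH_\CC$ whose contractions are exactly the operators $\theta_u$ with $u$ thin.

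\smallskip
$\underline{\text{Step 3}}$: \emph{The closure of a thin leaf is null.}
Let $\cl$ be a small piece of the thin leaf through the given point. Let $A$ be the smooth locus of its Zariski closure, with monodromy group $G$; we pass to a finite \'etale cover as in (M3). By (M1), the following are sub-VMHS on $A$, up to Tate twists:
\begin{gather*}
\fg^{(1)}=\ker\big(\Sym^3H^\vee\to H^\vee\otimes\mathfrak{sp}(H)/\fg\big),\qquad
\fk=\mathrm{im}\big(H\otimes\fg^{(1)}\to\fg\big),\\
\MM:=\{a\in H\mid\fk a=0\}.
\end{gather*}
At points of $\cl$, the thin vectors are tangent to $A$, so the contractions of $C$ lie in $\gr_F\fg$. Since $\gr_F$ is exact, $C\in\gr_F\fg^{(1)}$. Therefore $\theta_u\in\gr_F\fk$ for thin $u$, and $\theta_u$ kills $\gr_F\MM$. By (M2), the Hodge filtration of $\MM$ is flat on $A$, and $G$ acts trivially on $\MM$.

The line $\lambda$ is flat along $\cl$. Lemma \ref{AS} and Griffiths transversality give $\fg\omega\subset F^2$ on $A$. At the polarized points, which form a nonempty open subset of $A$, Lemma \ref{linalg} gives $\omega\in\MM$. Hence $\lambda=F^3\MM$ is flat on $A$.

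\smallskip
$\underline{\text{Step 4}}$: \emph{Conclusion.}
If $\gamma\le e$, then $\cl$ is a null leaf, and by Step 3 it is open in $A$. Then $E$ would be integrable by Lemma \ref{basic}(ii). So $\gamma>e$, and $\eta$ is flat along $\cl$.

Since $A$ is null, $\cp\subset F^2$ is a flat subbundle on $A$, and we may apply Lemma \ref{AS} to $\eta$. Together with \eqref{transv} and $\fg\omega=0$, it gives $\fg\xi\subset F^2$. By Lemma \ref{linalg}, $\xi\in\MM$. Thus $\fg\cdot\eta=0$, and Lemma \ref{AS} shows that $\eta$ is flat on $A$. Any curve in $\bar A$ through the given point has the required property.

Finally, suppose that $u=s\partial_s$ is null. Then the residue $\mathrm{Res}_E$ kills $\lambda$ and preserves $\cp$, and $\nabla_u\eta=(e+\mathrm{Res}_E)\eta$. This is nonzero because the residue is nilpotent. So the curve is not a fiber.
\end{proof}

\section{An extremal divisor}\label{S4}

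We now prove Theorem \ref{main}. Suppose that it fails. Let $r$ be the largest rank of a non-integrable divisor over $Y$, and let $\cb$ be the set of non-integrable divisors of rank $r$. For $E\in\cb$ and a divisor $\Theta$ on an algebraic model, put
\[
\mu_\Theta(E)=\ord_E(\Theta)/e(E).
\]
We shall show that these ratios have a mean value property along the curves of Proposition \ref{curves}, and that they attain a minimum. Two observations will be used repeatedly.
\begin{enumerate}[label=\textbf{(O\arabic*)},leftmargin=1.4cm]
\item Let $S$ be algebraic, and suppose that a non-integrable boundary family of rank $r$ maps to $S^\sharp$. If the image contains a regular point, then $S^\sharp$ is non-integrable of rank $r$. The proviso holds if the image is Zariski dense in $S$, or if $r(S^\sharp)\le r$.
\item Let $E\in\cb$, and let $E'$ be a boundary component of a (possibly analytic) model which contains the center of $E$. If $r(E')\le r$, then $E'$ is non-integrable of rank $r$.
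\end{enumerate}
The first follows from Lemma \ref{basic}(i) and the maximality of $r$, since $S^\sharp$ is dominated by a divisor. For the second, let $x\in X_J$ be the image of a general point of $E$. The rank of $\kappa$ at $x$ is at least $r$, so $\kappa|_{E'}$ has constant rank $r$ near $x$. If $E'$ were integrable, then so would be $X_J^\sharp$ and $E^\sharp$, by Lemma \ref{basic}(iii) and (i).

\begin{lem}\label{mean}
Let $E\in\cb$ be a divisor on an algebraic model, and fix finitely many divisors $\Theta$ on that model. There are a nonconstant map from a smooth projective curve $C$ to $E$, passing through a general point, and finitely many $E_x\in\cb$ and $c_x>0$, such that $\lambda\cdot C=0$ and
\begin{equation}\label{meaneq}
\Theta\cdot C=\sum\nolimits_x c_x\big(\mu_\Theta(E_x)-\mu_\Theta(E)\big)
\end{equation}
for each $\Theta$. If $C$ is contracted in $Y$, then every $E_x$ has the same center on $Y$ as $E$.
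\end{lem}

\begin{proof}
Pass to a higher model whose boundary supports all the $\Theta$, and such that the open stratum $E^\circ$ is small enough for \eqref{expand}. By Proposition \ref{curves} and the countability of the components of the Hilbert scheme, there is an algebraic family of curves in $E^\sharp$ which dominates $E$ and along which $\lambda$ and $\eta$ are flat. Cut it down and compactify it. We obtain a normal variety $\tilde E$, a proper fibration $\tilde E\to P$ in connected curves, and a rational map $\tilde E\dashrightarrow E^\sharp$ which is generically finite over $E$.

Finitely many prime divisors $B\subset\tilde E$ dominate $P$ and map outside $E^\circ$. Each defines a divisorial valuation of $\CC(E)$. After blowing up, we may assume that each $B$ dominates a component $S$ of some $E\cap E'$, where $E'$ is another boundary component. Let $C$ be a general fiber of $\tilde E\to P$.

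Let $x\in C\cap B$, and let $t$ be a local equation of $B$. Let $s$ be the fiber coordinate of $E^\sharp$ and $s'$ an equation of $E'$. On $\tilde E$ we have $s=t^av$ and $s'=t^bv'$, with $v,v'$ units, $a\in\ZZ$ and $b>0$. Along each curve the connection has the nilpotent residue $a\,\mathrm{Res}_E+b\,\mathrm{Res}_{E'}$. This preserves the flat line $\lambda$, and hence kills it.

Rescaling $s$ by $c\in\Gm$ preserves the flatness of $\lambda$. So we have a dominant map $\tilde E\times\Gm\dashrightarrow E^\sharp$, on which the periods of $\lambda$ locally factor through $P\times\Gm$. Letting $t\to0$, we see that they equal the periods of $\lambda$ at the points
\[
(s,s')=\big(c\,v|_B\,\tau^a,\ v'|_B\,\tau^b\big)\in S^\sharp\qquad(\tau\in\Gm).
\]
This formula defines a dominant map $B\times\Gm^2\dashrightarrow S^\sharp$. Thus the null foliations of $E^\sharp$ and $S^\sharp$ come from the same foliation of $P\times\Gm$. By Lemma \ref{basic}(ii), $S^\sharp$ is non-integrable of rank $r$. The same computation shows that $\ci_S$ vanishes along $E$.

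By \eqref{compat}, the expansion \eqref{expand} and the bundle $\cp$ extend over the general points of $S$. Let $e'$ be the order along $S$ of $\xi|_E$ modulo $\cp$. On $C$, the section $\eta$ is flat for a logarithmic connection with nilpotent residue, so it has neither a zero nor a pole at $x$. This says that
\begin{equation}\label{ab}
a\,e(E)+b\,e'=0 .
\end{equation}
At a point of $C$ over $E^\circ$, the same argument shows that $s$ has neither a zero nor a pole. Hence $E\cdot C=\sum_xa_x$. Also $\lambda\cdot C=0$, since the connection on $\lambda|_C$ has no poles.

Let $E_x$ be the divisor of the monomial valuation along $S$ with $\ord(s)=k>e'$ and $\ord(s')=1$. Then $E_x^\sharp$ dominates $S^\sharp$, so $E_x\in\cb$. By \eqref{compat}, $e(E_x)=k\,e(E)+e'$. Moreover $\ord_{E_x}\Theta=k\,\ord_E\Theta+\ord_{E'}\Theta$. Using \eqref{ab} we find
\[
\Theta\cdot C=\sum_xb_x\big(\ord_{E'}\Theta-\mu_\Theta(E)\,e'_x\big)
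=\sum_xb_x\,e(E_x)\big(\mu_\Theta(E_x)-\mu_\Theta(E)\big).
\]
The last assertion holds because $S$ meets the general curve of the family.
\end{proof}

Since $\kappa$ is generically injective, $\lambda$ is big. Fix an effective divisor $\Delta$ on $Y$ such that $k\lambda-\Delta$ is ample for some $k>0$.

\begin{lem}\label{minimum}
The function $\mu_\Delta$ attains its minimum on $\cb$. Let $S\subset Y$ have maximal dimension among the centers of minimizers. Then there is an $n$ such that $e(E)\le n\cdot\ord_EI_S$ for every minimizer $E$ with center $S$.
\end{lem}

\begin{proof}
$\underline{\text{Step 1}}$: \emph{Finitely many strata.}
Let $\Sigma$ be an irreducible component of the closure of the union of the centers of all $E\in\cb$. Shrink it so that it is smooth, lies in one stratum, and has only regular points above it. It still contains the generic point of some center, so $r(\Sigma^\sharp)=r$ by (O1). Shrink it further so that Lemma \ref{formal} applies, and repeat with the remaining centers. By Noetherian induction, finitely many such $\Sigma$ contain the generic points of all centers. Let $\Pi$ be the union of their finite sets.

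Now let $E\in\cb$ have center $S_E$, with generic point in $\Sigma$. At a general point of $S_E$ take the analytic model of Lemma \ref{formal}(ii). Let $E_j$ be its boundary components through the center of $E$, with multiplicities $(\delta_j,e_j)\in\Pi$, and put $w_j=\ord_E(E_j)>0$. By \eqref{compat},
\begin{equation}\label{sums}
\ord_E\Delta=\sum w_j\delta_j,\qquad e(E)=\sum w_je_j .
\end{equation}
If $e_j>0$, then $E_j$ lies over the zero set of $\ci_\Sigma$, so $r(E_j)\le r$. By (O2) and \eqref{compat}, $E_j$ is non-integrable of rank $r$, and $e(E_j)=e_j$.

\smallskip
$\underline{\text{Step 2}}$: \emph{Algebraization.}
Let $e_j>0$, and let $S_j\supset S_E$ be the Zariski closure of the image of $E_j$ in $Y$. We claim that some $E'_j\in\cb$ has center $S_j$ and $\mu_\Delta(E_j')=\delta_j/e_j$.

By (O1), $S_j^\sharp$ has rank $r$, so $\ord_{E_j}\ci_{S_j}=e_j$. The ideal $\fa=\ci_{S_j}+I_{S_j}^{e_j+1}$ is algebraic near the generic point of $S_j$, and $\ord_{E_j}\fa=e_j$. Take an algebraic model $X$ on which (an extension of) $\fa$ and $\Delta$ become divisors supported in the boundary. A general point of $E_j$ maps to a stratum $X_J$, and $E_j$ assigns positive weights to the components through $X_J$. Let $v$ be the monomial valuation along $X_J$ with these weights, and $E_j'$ its divisor.

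The stratum $X_J$ lies in the zero set of $\fa$. So it maps dominantly to $S_j$, and $r(X_J^\sharp)\le r$. By (O1), $X_J^\sharp$ is non-integrable of rank $r$, and hence $E'_j\in\cb$. Finally $v(\Delta)=\delta_j$ and $v(\fa)=e_j<v(I_{S_j}^{e_j+1})$, so $v(\ci_{S_j})=e_j$. The claim follows from \eqref{compat}.

\smallskip
$\underline{\text{Step 3}}$: \emph{The minimum.}
By \eqref{sums} and Step 2, every value of $\mu_\Delta$ is bounded below by another of its values of the form $\delta/e$ with $(\delta,e)\in\Pi$. So the minimum is attained.

If $E$ is a minimizer with center $S$, then \eqref{sums} shows that every $E_j'$ is a minimizer. By the choice of $S$, all the $S_j$ equal $S$. Hence $\ord_EI_S\ge\sum_{e_j>0}w_j$, and we may take $n$ to be the largest second coordinate occurring in $\Pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $S$ and $n$ be as in Lemma \ref{minimum}. Let $\mu$ be the minimum, and $\cb_0$ the set of minimizers with center $S$. By (O1), $S^\sharp$ has rank $r$. Put $\fa=\ci_S+I_S^n$, so that $e(E)=\ord_E\fa$ for all $E\in\cb_0$.

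Choose a sequence of blow-ups $\pi\colon X\to Y$ on which $\fa$ and $\Delta$ become divisors supported in the boundary. Choose also an effective divisor $\Xi$, supported in the boundary, such that $-\Xi$ is $\pi$-ample.

Let $E\in\cb_0$, and let $E_i$ be the boundary components of $X$ through its center. If $\ord_{E_i}\fa>0$, then $E_i$ has center $S$, and so $E_i\in\cb$ by (O2). In that case
\[
\ord_{E_i}\Delta\ \ge\ \mu\,e(E_i)\ \ge\ \mu\,\ord_{E_i}\fa .
\]
Summing with the weights $\ord_E(E_i)$, and using $\ord_E\Delta=\mu\,\ord_E\fa$, we see that equality holds. Thus all these $E_i$ lie in $\cb_0$. Summing in the same way for $\Xi$ gives $\mu_\Xi(E)\ge\min\mu_\Xi(E_i)$, the minimum being taken over these $E_i$. Therefore $\mu_\Xi$ attains its minimum on $\cb_0$ at a boundary component of $X$. From now on, let $E$ be this component.

Apply Lemma \ref{mean} to $E$, with the two divisors $\pi^*\Delta$ and $\Xi$. Formula \eqref{meaneq} gives $\pi^*\Delta\cdot C\ge0$. But $\lambda\cdot C=0$ and $k\lambda-\Delta$ is ample. So $C$ is contracted by $\pi$, and $\pi^*\Delta\cdot C=0$. It follows that every $E_x$ lies in $\cb_0$, and \eqref{meaneq} now gives $\Xi\cdot C\ge0$. This is impossible, because $C$ is nonconstant in $X$ and $-\Xi$ is $\pi$-ample.
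\end{proof}

\section{Semiampleness of the Hodge line}\label{S5}

It remains to check the two conditions of Theorem \ref{crit}. Let $y\in Y_I$, and let $H^{a,b}$ be the Deligne splitting of the limiting MHS at $y$. Then $\lambda_y=H^{3,q}$ for a unique $q=q(y)\in\{0,1,2,3\}$. The Kulikov type, in the sense of \cite{KL}, is $q+1$.

The only nonzero piece with $b=0$ is the line $L_y:=H^{3-q,0}$. It equals $N^q\lambda_y$ for $N=\sum N_i$, and $Q$ pairs $\lambda_y$ perfectly with $\bar L_y$. Let $K_y$ be the smallest rational sub-MHS containing $L_y$. Every $N_i$ kills $L_y$, hence $K_y$. So $K_y$ lies in the stalk of $j_*\VV_\QQ$, where $j\colon Y\setminus D\hookrightarrow Y$. The following lemma does not use completeness or the dimension of $Y$.

\begin{lem}\label{flatK}
Let $c\colon C\to Y$ be a map from a connected projective nodal curve, such that $c^*\lambda$ has degree zero on every component. Then $q$ is constant on $C$. The spaces $L_y$ and $K_y$ form local systems $L$ and $K$ on $C$, and the MHS on $K$ is locally constant.
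\end{lem}

\begin{proof}
We may assume that $C$ is smooth. On the dense open set mapping to a single stratum $Y_I$, the line $\lambda$ is flat in $\gr^W_{3+q}$. So $L$ is flat in $\gr^W_{3-q}$. By transversality $\nabla L\subset L+F^{2-q}W_{2-q}$, and the last term is zero. Thus $L$ is flat. By (M1) it lies in the constant sub-VMHS $H^G$, and therefore $K$ is constant as well.

At any other point $y\in Y_J$ of $C$, the local monodromy of $K$ is finite and unipotent, hence trivial. So $K$ is killed by an element of the open cone spanned by the $N_i$, $i\in J$. As in \eqref{relwt}, its inclusion in the limiting MHS at $y$ respects $W_\bullet$, and by continuity it respects $F^\bullet$. By strictness it is a sub-MHS there, with $L$ of type $(3-q,0)$. Hence $q(y)=q$, $L_y=L$ and $K_y=K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tA}]
\emph{Condition} (a). It is enough to show that, at a general point of $S$, a vector killed by the top Higgs field of $\TT_S$ is killed by its whole Higgs field. If $q\ge1$, then $\TT_S$ has level at most two, and its Hodge filtration is determined by $F^3$. If $q=0$, then $\lambda\subset W_3$ and $F^2W_2=0$, so such a vector lifts to a null vector of $S^\sharp$. By Theorem \ref{main} it is killed by the Higgs field of a sub-VMHS $\MM\supset\lambda$, and $\TT_S$ is a subquotient of $\MM$.

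\emph{Condition} (b). We may take $C$ connected. The form $Q$ identifies $c^*\lambda$ with the dual of the flat line bundle defined by $\bar L$. So it is enough to show that the pure Hodge structure $\gr^W_{3-q}K$ has finite monodromy on $C$. The monodromy preserves this Hodge structure and the lattice induced by $K\cap\VV_\ZZ$.

If $q=3$ the structure has rank one, and if $q=2$ it is that of an elliptic curve. In both cases its group of integral automorphisms is finite. If $q=0$ it is polarized by $Q$, which the monodromy preserves, so again we have finiteness.

Let $q=1$. At $y\in Y_I$ write $N_i\omega=n_il$, with $l$ a generator of $L_y$. On the torus $\{y\}^\sharp$, the line $\lambda$ is spanned by $\omega+\big(\sum n_i\,\ell(z_i)\big)l$. By Theorem \ref{tB} the level sets of $\sum n_i\log z_i$ are algebraic. So we may scale $l$ to make all the $n_i$ rational.

Let $N$ be a rational combination of the $N_i$ with $N\omega=n(N)\,l\neq0$. Then $K_y\subset\mathrm{im}\,N$, and $\beta_N(Na,b)=Q(a,b)$ defines a rational Hodge form on $K_y$. We have $n(N)\beta_N(l,\bar l)=Q(\omega,\bar l)$, which does not depend on $N$. So the difference of two of the rational forms $n(N)\beta_N$ has $l$ in its radical, and it vanishes by the minimality of $K_y$. Thus all the $\beta_N$ are rationally proportional. For $N$ in the open cone, $\pm\beta_N$ is a polarization.

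A form $\beta_N$ defined at the general points of a branch of $C$ is flat, and it specializes to one of these forms at each special point. Hence the primitive integral polarization proportional to the $\beta_N$ is flat on all of $C$. The monodromy is therefore finite.
\end{proof}

\begin{rem}\label{surj}
Theorem \ref{tA} remains true if $\dim Y\ge m$ and $\kappa$ is only generically surjective. For $u\in\ker\kappa$, the relation $\theta_u\theta_v\omega=\theta_v\theta_u\omega=0$ gives $\theta_u=0$. So the period image has dimension $m$. By \cite{BBT1}, after a finite cover $\VV$ is generically pulled back from a complete variation on this image. Semiampleness is unaffected by pullback along surjective morphisms of normal projective varieties.
\end{rem}

\section{Geometric applications}\label{S6}

\subsection{Cubic sevenfolds}\label{S6.1}
Let $X=\{f=0\}\subset\PP^8$ be a cubic, with Jacobian ideal $J$ and complement $U$. If $X$ is smooth, then Griffiths's residue theory identifies $H^{5,2}$ with the line spanned by the residue of $\omega_f=\Omega/f^3$, where $\Omega$ is the Euler form. It identifies $H^{4,3}$ with the space of cubic forms modulo $J_3$, which is the tangent space to moduli. Hence the variation $H^7(X,\ZZ)(2)$ is complete, and $\kappa$ is an isomorphism everywhere on the moduli stack.

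Recall that $X$ is $2$-log-canonical if its minimal exponent is at least $3$, or equivalently if its Hodge ideal $I_2(X)$ is trivial. It is $2$-rational if the minimal exponent exceeds $3$. We use three known facts.
\begin{enumerate}[label=\textbf{(H\arabic*)},leftmargin=1.4cm]
\item If $X$ is $2$-rational, then it is GIT stable, and every smoothing has $q=0$ \cite[\S1]{Pa1}.
\item If $X$ is $2$-log-canonical, then for every smoothing with unipotent monodromy, specialization induces $\gr^2_FH^7(X)\cong\gr_F^2H^7_{\lim}$. This is \cite[Thm.~B]{KL} for isolated singularities and smooth total space. For the general case see \cite{FL} and \cite[\S2.5]{Pa2}.
\item If $X$ is $2$-log-canonical, then $[\omega_f]\ne0$ in $H^8(U)$, and $g\mapsto g\,\Omega/f^4$ induces an isomorphism $H^0(\PP^8,I_3(X)(3))/J_3\cong\gr_F^5H^8(U)$. See \cite[Prop.~2.1]{KT}, which follows \cite{DS}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{tC}]
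In \S\ref{S5} we verified conditions (a) and (b) of Theorem \ref{crit}. Since $\kappa$ is everywhere injective, the Hodge line has positive degree on the completion of every nonconstant curve in the moduli stack of smooth cubics. These are the hypotheses of \cite[Thm.~1.7]{BFMT}. That theorem gives a normal projective compactification $\BBH$ of the moduli space of \emph{smooth} cubics, on which the Hodge line is ample, and which satisfies (ii).

Let $\mathbf P=|\co_{\PP^8}(3)|$. Choose an alteration $\pi\colon\tilde{\mathbf P}\to\mathbf P$ with snc discriminant and unipotent local monodromy. By (ii), the period map $\Phi$ is a morphism on $\tilde{\mathbf P}$.

\smallskip
$\underline{\text{Step 1}}$: \emph{Regularity.}
We claim that $\omega_f$ generates $\lambda$ over the $2$-log-canonical locus. Take a disk transverse to a boundary component at a general point, with central fiber $X_0$ in that locus. Write $\omega_{f_t}=t^kv(t)$, where $v$ generates $\lambda$.

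A cycle $\gamma\in H_8(U_0)\cong H^7(X_0)$ persists in the nearby $U_t$, and this is the specialization map. The period $\int_\gamma\omega_{f_t}=t^k\langle v(t),\gamma\rangle$ is holomorphic at $t=0$. By (H2), $\langle v(0),\gamma\rangle\ne0$ for some $\gamma$, so $k\ge0$. By (H3), $\int_\gamma\omega_{f_0}\ne0$ for some $\gamma$, so $k\le0$. This proves the claim.

Thus $\lambda=\pi^*\co_{\mathbf P}(3)$ over the $2$-log-canonical locus. There $\Phi$ contracts the connected components of the fibers of $\pi$, and Zariski's main theorem gives (iii).

\smallskip
$\underline{\text{Step 2}}$: \emph{The open embedding.}
By (H1) and (iii), $\Phi$ induces a birational morphism $\mathcal M\to\BBH$. As the target is normal, it is enough to show that this morphism is quasi-finite.

Let $\{f_t\}$ be a curve of $2$-rational cubics contracted by $\Phi$. Lift it to a complete curve in $\tilde{\mathbf P}$, on which $\lambda$ then has degree zero. By (H1) we have $q=0$, so $\lambda=L$ is flat by Lemma \ref{flatK}. Hence, after rescaling $f_t$, the periods of $\omega_{f_t}$ over cycles in $U_{t_0}$ are constant near a general $t_0$. Differentiating, we find that $\dot f\,\Omega/f^4$ is exact on $U_{t_0}$.

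Let $\mathcal X$ be the total space of the family. By the restriction theorem for Hodge ideals \cite{MP}, $I_2(\mathcal X)$ is trivial, and $I_3(\mathcal X)$ restricts to $I_3(X_{t_0})$ for general $t_0$. Since $f^{-3}\in F_2\,\co(*\mathcal X)$, we have $\partial_t(f^{-3})\in F_3\,\co(*\mathcal X)$, and so $\dot f\in I_3(X_{t_0})$. Now (H3) gives $\dot f\in J_3$. The curve is therefore tangent to the $\mathrm{PGL}_9$-orbits, and is constant in $\mathcal M$. This proves (i).
\end{proof}

\subsection{Fano manifolds and quasi-homogeneous singularities}\label{S6.2}

\begin{proof}[Proof of Corollary \ref{cD}]
By Remark \ref{surj}, it suffices to check that $\kappa$ is generically surjective. In case (i) this is part of the definition in \cite{IM}: contraction with a generator of the top Hodge piece maps $H^1(T_X)$ isomorphically onto the next piece.

In case (ii), let $R$ be the Jacobian ring of $f$, graded so that $f$ has degree one. The spectral minimum $\sum w_i=\frac{n-2}{2}$ lies in $\frac12\ZZ$. So the class of $dz_1\wedge\dots\wedge dz_{n+1}$ lies in the $(-1)^n$-eigenspace of the monodromy on the vanishing cohomology. This eigenspace is defined over $\QQ$, and is pure and polarized. By Steenbrink's residue theory (\cite{St}, reviewed in \cite[\S2]{KL}), its Hodge pieces are $R_0,R_1,R_2,R_3$, and the Higgs field of a deformation $f+tg$ is multiplication by $g$, up to nonzero constants. Here $R_0=\CC$, and $g$ ranges over all polynomials of degree one. Thus $\kappa$ is surjective.
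\end{proof}

\begin{rem}
Case (ii) includes quartic forms in six variables. Adding Fermat terms and applying the Sebastiani--Thom formula, one also obtains semiampleness of the line spanned by the volume form for the cones over cubic fivefolds, cubic sixfolds and quartic threefolds.
\end{rem}

\end{document}
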